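\documentclass[a4paper,12pt,twoside]{amsart}

\usepackage{amsfonts,amssymb}
\usepackage[left=2.3cm,top=3.3cm,right=2.3cm,bottom=2.7cm]{geometry}
\usepackage{mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=black]{hyperref}

\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\cA{\mathscr{A}}
\def\cB{\mathscr{B}}
\def\cC{\mathscr{C}}
\def\cD{\mathscr{D}}
\def\cF{\mathscr{F}}
\def\cO{\mathscr{O}}
\def\cR{\mathscr{R}}
\def\cS{\mathscr{S}}
\def\cT{\mathscr{T}}

\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\gr}{gr}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}

\theoremstyle{definition}
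\newtheorem{defi}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{exam}[lemm]{Example}

\begin{document}
\title{On the conservativity conjecture for varieties over an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{conservativity conjecture, rational cohomology tori, M-regular sheaves}
\subjclass[2020]{14C15, 14C25, 14F17, 14K12}

\begin{abstract}
The conservativity conjecture predicts that a morphism of complex projective varieties which is an isomorphism on rational cohomology is an isomorphism of motives. We prove this for varieties mapping to an abelian variety with fibers whose motives are built from curves, in every dimension and with arbitrary singularities. In particular, every projective rational cohomology torus has the rational Chow ring and the Chow motive of its Albanese variety.
\end{abstract}
\maketitle

\section{Introduction}

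Let $f: X\rightarrow Y$ be a morphism of complex projective varieties such that $f^*: H^*(Y,\Q)\rightarrow H^*(X,\Q)$ is bijective. The conservativity conjecture (see \cite{Ay}) predicts that $f$ is an isomorphism in Voevodsky's category of motives with rational coefficients, and hence that $f_*$ is bijective on all rational Chow groups. For a finite morphism from a fake projective plane to $\mathbb{P}^2$, this is already a case of Bloch's conjecture on surfaces with $p_g=0$, of which a proof was announced only recently \cite{OA}. In arbitrary dimension, the prediction is known
\begin{itemize}
\item[(A)] when the motives of $X$ and $Y$ are of abelian type, by the work of Kimura \cite{Ki} and Wildeshaus \cite{Wi};
\item[(B)] on Chow groups, when $Y$ is an abelian variety, $X$ has quotient singularities and $f$ is a Galois cover with abelian group, by Jiang and Yin \cite{JY}.
\end{itemize}

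Statement (B) is about {\em rational cohomology tori}, namely varieties $X$ for which the cup product $\bigwedge^*H^1(X,\Q)\rightarrow H^*(X,\Q)$ is bijective. They were studied by Catanese \cite{Ca} and by Debarre, Jiang and Lahoz \cite{DJL}, and Sawin showed in the appendix to \cite{DJL} that they can be of general type. Their Albanese morphism is finite and is an isomorphism on rational cohomology. It need not be Galois.

\begin{exam}\label{example}
Let $\tilde{T}\rightarrow T$ be a ramified double cover of smooth projective varieties, with involution $\iota$. Let $E$ be an elliptic curve and let $t$ be a translation of $E$ of order $2$. As $t$ acts trivially on cohomology, the double cover
$$(\tilde{T}\times E)/\langle\iota\times t\rangle\rightarrow T\times (E/\langle t\rangle)$$
is an isomorphism on rational cohomology. Taking for $T$ an elliptic curve, we get a surface $T_1$ which is a rational cohomology torus of Albanese degree $2$. Now repeat the construction with a double cover of $T_1$ branched along a smooth irreducible curve $D$ which is not preserved by the Albanese involution. We get a rational cohomology torus of Albanese degree $4$. Its Albanese morphism is not Galois, since it has both ramified and unramified points over a general point of the image of $D\times E$.
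\end{exam}

In this article, we remove the assumptions on the Galois group and on the singularities in (B). We also allow $Y$ to be any variety over an abelian variety, with a condition only on the fibers. We say that a projective scheme is {\em of curve type} if its motive lies in the thick triangulated subcategory generated by all Tate twists of motives of smooth projective curves. Examples are schemes of dimension $\leq 1$, surfaces with uniruled components, toric varieties, flag varieties, and smooth rationally connected threefolds (see \cite{GG} for the last ones).

\begin{theo}\label{main}
Let $A$ be a complex abelian variety and let $f: X\rightarrow Y$ be a morphism of projective schemes over $A$. Assume that the closed fibers of $X\rightarrow A$ and $Y\rightarrow A$ are of curve type, for instance that they have dimension $\leq 1$. If $f^*: H^*(Y,\Q)\rightarrow H^*(X,\Q)$ is bijective, then $f$ induces an isomorphism of rational motives. In particular,
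$$f_*:\CH_r(X,i)_{\Q}\rightarrow \CH_r(Y,i)_{\Q}$$
is bijective for all $r$ and $i$.
\end{theo}

The total spaces $X$ and $Y$ are in general far outside the scope of (A). Indeed, every smooth projective variety is dominated by one which is finite over an abelian variety, so its motive is a direct summand of one of those allowed in Theorem \ref{main}.

\begin{coro}\label{tori}
A morphism from a projective variety to an abelian variety which is an isomorphism on rational cohomology is an isomorphism of rational motives. In particular, if $X$ is a smooth projective rational cohomology torus, its Albanese morphism $a_X: X\rightarrow A_X$ induces an isomorphism of Chow motives and a ring isomorphism $\CH^*(A_X)_{\Q}\simeq \CH^*(X)_{\Q}$.
\end{coro}

When the fibers are finite, a small part of the cohomology is enough.

\begin{theo}\label{finite}
Let $f: X\rightarrow Y$ be a morphism of finite schemes over $A$. Then $f$ induces an isomorphism of rational motives in each of the following cases:
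\begin{itemize}
\item[(1)] $f^*$ is bijective on $\gr^0_FH^*(-,\C)$;
\item[(2)] $X$ and $Y$ are smooth and connected, $f$ is surjective, and $p_g(X)=p_g(Y)$.
\end{itemize}
\end{theo}

Theorem \ref{main} is deduced from a statement about constructible motives on $A$, Theorem \ref{general}, which also applies to cohomologically trivial automorphisms (Corollary \ref{automorphism}). We do not prove the conjecture without a hypothesis on the fibers: for $A=0$, this would be the prediction for an arbitrary $f$.

Note that the cone of $f^*$ is usually a non-zero complex of sheaves on $A$, and only its hypercohomology vanishes. Simple perverse sheaves on $A$ with Euler characteristic zero are twisted pull-backs from quotients of $A$, by results of Kr\"amer--Weissauer, Weissauer and Schnell (see \cite{KW, Sch}). But no perverse $t$-structure is known on motives, so this description cannot be lifted directly. We use instead the truncation of a motive to its part of weight $\leq 1$. Such truncations are due to Ayoub and Zucker \cite{AZ}, Pepin Lehalleur \cite{PL} and Vaish \cite{Va}, and we include a proof of the version that we need. The resulting pieces are controlled by the decomposition theorem of \cite{CJ, PPS}. For covers, its use to show that a direct summand comes from a quotient of $A$ goes back to \cite{CJ}; see also \cite{DJL, J}.

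\section{Notations and Preliminaries}

Schemes are quasi-projective over $\C$ or over a field of characteristic $0$. A point need not be closed, and $\dim x$ is the dimension of the closure of $x$. We write $p: A\rightarrow\Spec\C$ for the structure morphism of a complex abelian variety.\\

We denote by $\DM(S)$ the triangulated category of constructible motives over $S$ with rational coefficients \cite{CD}. It is idempotent complete, and it has the six operations, with base change, localization triangles and purity. It satisfies {\em continuity}: objects and morphisms over the generic point of a variety extend to a dense open subset, uniquely up to shrinking, and those over an algebraic closure descend to a finite extension. We write $M_x\in\DM(k(x))$ for the stalk of $M$ at $x$. By continuity and localization, a motive whose stalks vanish is zero.

Over a field $k$, the category $\DM(k)$ is that of Voevodsky's geometric motives, and extension of the base field is faithful. For $g: X\rightarrow \Spec k$, we put $h(X)=g_!\Q_X$. If $X$ and $Y$ are smooth and projective and $X$ has pure dimension $d$, then
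\begin{eqnarray}\label{hom}
\Hom(h(X), h(Y)[i])=H^{2d+i}_{\mathrm{mot}}(X\times Y,\Q(d)).
\end{eqnarray}
For $X$ projective, $\CH_r(X,i)_{\Q}=\Hom(h(X)(r)[2r+i],\Q)$.

For $S$ of finite type over $\C$, there is a realization functor from $\DM(S)$ to the derived category of mixed Hodge modules, commuting with the six operations \cite{Tu}. For $M\in\DM(A)$, we denote by $H^*(M)$ the cohomology of the realization of $p_*M$. It is a graded mixed Hodge structure.\\

We shall often use the following formal fact. Let $\cA$ and $\cB$ be thick subcategories of $\DM(S)$ with $\Hom(\cA,\cB)=0$. Then the objects $M$ which fit in a triangle $M'\rightarrow M\rightarrow M''$ with $M'\in\cA$ and $M''\in\cB$ form a thick subcategory $\langle\cA,\cB\rangle$, and $M'$, $M''$ are exact functors of $M$.\\

A motive over $k$ is {\em of type $0$} if it is a direct summand of $h(X)$ with $X$ finite and \'etale over $k$. It is {\em of type $1$} if it is a direct summand of the Chow motive $h^1(C)$ of a smooth projective curve $C$. The motives of type $0$ (resp. $1$) form a semisimple abelian category, equivalent to that of finite-dimensional rational Galois representations with finite image (resp. abelian varieties over $k$ up to isogeny). For any smooth projective $X$, there is a decomposition
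\begin{eqnarray}\label{murre}
h(X)=h^0(X)\oplus h^1(X)\oplus P,
\end{eqnarray}
where $h^e(X)$ is of type $e$ and $P$ has no $\ell$-adic cohomology in degrees $0$ and $1$. See \cite{Mu} and \cite[Sections 3 and 4]{Sc} for these facts.

\begin{lemm}\label{field}
Let $N$ be of type $e\in\{0,1\}$ and let $P$ be a direct summand of $h(X)$, with $X$ smooth and projective over $k$. Then $\Hom(N,P[i])=0$ for $i\neq 0$. If $P$ has no cohomology in degrees $\leq e$, then also $\Hom(N,P)=0$.
\end{lemm}
\begin{proof}
We may assume that $k$ is algebraically closed, and that $N=\Q$ or $N=h^1(C)$ with $C$ connected. For $N=\Q$, the group (\ref{hom}) is zero for $i\neq 0$ and injects into $H^0(X)$ for $i=0$.

Let $N=h^1(C)$. The motivic cohomology of $C\times X$ with coefficients $\Q(1)$ consists of the units in degree $1$ and the Picard group in degree $2$. The units come from $X$ and are killed by the projector onto $h^1(C)$. Thus only $i=0$ contributes, and the description of the Picard group of a product gives
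$$\Hom(h^1(C),h(X))=\Hom(h^1(C),h^0(X))\oplus \Hom(\Pic^0(C),\Pic^0(X))_{\Q}.$$
The second summand is detected on $H^1$. Hence, if $H^1(P)=0$, any morphism $h^1(C)\rightarrow P\subset h(X)$ factors through $h^0(X)$. If moreover $H^0(P)=0$, the projector onto $P$ kills $h^0(X)$ by the first case, and the morphism is zero.
\end{proof}

Let $\cT^e(k)$ be the thick subcategory generated by the motives of type $e$. By Lemma \ref{field}, its objects are the finite direct sums of shifts of simple motives of type $e$, and $\Hom(\cT^0(k),\cT^1(k))=0$. Put $\cT(k)=\langle\cT^0(k),\cT^1(k)\rangle$. Each $N\in\cT(k)$ has a functorial triangle
$$N^0\rightarrow N\rightarrow N^1,\qquad N^e\in\cT^e(k).$$

Let $N$ be of type $e$ over the function field of a complex variety $Z$. By continuity, there are a smooth affine dense open subset $U\subset Z$, a smooth projective morphism $g: X_U\rightarrow U$ of relative dimension $e$, and a direct summand $N_U$ of $g_*\Q$ with generic stalk $N$. We can arrange that all stalks of $N_U$ are of type $e$: for $e=1$, take $N_U$ inside the relative $h^1$ defined by an \'etale multisection. We call $N_U$ a {\em spreading} of $N$. Its realization is $V[-e]$, where $V\subset R^eg_*\Q$ is a subvariation of Hodge structures.\\

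We shall work with two thick subcategories of $\DM(S)$.
\begin{itemize}
\item $\cD(S)$ consists of the motives $M$ with $M_x\in\cT(k(x))$ for all $x\in S$. It is stable under pull-backs and under extension by zero.
\item $\cC(S)$ is generated by the $g_!\Q_X$ for all $g: X\rightarrow S$. It is stable under $f^*$ and $f_!$.
\end{itemize}
By resolution of singularities, $\cC(S)$ is also generated by the $g_*\Q_X$ with $X$ smooth and connected and $g$ projective. It contains $g_*\Q_X$ for any morphism $g$ with $X$ smooth, as one sees from purity and a relative compactification with simple normal crossing boundary.

The {\em level} of $M\in\cD(S)$ is
$$\lambda(M)=\max\{\dim x+e\mid x\in S,\ e\in\{0,1\},\ M_x^e\neq 0\},$$
with $\lambda(0)=-1$.

\begin{lemm}\label{level}
Let $M\in\cD(A)$ and $w=\lambda(M)$. Then $M\in\cC(A)$, and the maximum defining $\lambda(M)$ is attained by finitely many pairs $(x,e)$. All Hodge types $(r,s)$ of $H^*(M)$ satisfy $0\leq r,s\leq w$.
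\end{lemm}
\begin{proof}
By continuity and noetherian induction, $A$ has a finite stratification by smooth irreducible subvarieties $j: U\rightarrow A$ with the following property: the triangle $M_{\eta}^0\rightarrow M_{\eta}\rightarrow M_{\eta}^1$ at the generic point $\eta$ of $U$ extends over $U$, and its outer terms are direct sums of shifts of spreadings of simple motives. The maximum can then be attained only at the generic points of the strata. By localization, $M$ is a successive extension of shifts of motives $j_!N_U$. These are in $\cC(A)$, and $H^*(j_!N_U)$ is a direct summand of $H^*_c(X_U,\Q)$, where $\dim X_U\leq w$.
\end{proof}

\begin{lemm}\label{generic}
Let $S$ be smooth, let $g: X\rightarrow S$ be smooth and projective, and let $P$ be a direct summand of $g_*\Q_X$. If $M\in\cD(S)$, a morphism $M\rightarrow P$ which vanishes at the generic points of $S$ is zero.
\end{lemm}
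\begin{proof}
The morphism vanishes on a dense open subset, so it factors through the restriction of $M$ to the complement. It is thus enough to show that $\Hom(M',i^!P)=0$ for every nowhere dense closed subset $i: W\rightarrow S$ and every $M'\in\cD(W)$. We use noetherian induction on $W$.

Let $x$ be a generic point of $W$, of codimension $c\geq 1$ in $S$. By purity, $(i^!P)_x$ is a direct summand of $h(X_x)(-c)[-2c]$. The latter is a direct summand of $h(X_x\times\mathbb{P}^c)$ without cohomology in degrees $0$ and $1$. By Lemma \ref{field}, any morphism $M'\rightarrow i^!P$ vanishes at $x$. It then factors through the restriction of $M'$ to a proper closed subset of $W$, and is zero by induction.
\end{proof}

The geometric input is the following {\em decomposition theorem}, proved in \cite{CJ} for generically finite morphisms and in \cite[Theorem A]{PPS} in general. If $g: X\rightarrow A$ is a morphism from a smooth projective variety, then
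\begin{eqnarray}\label{decomposition}
g_*\omega_X\simeq\bigoplus_i q_i^*\cF_i\otimes Q_i,
\end{eqnarray}
where $q_i: A\rightarrow B_i$ is a quotient with connected kernel, $\cF_i$ is M-regular on $B_i$, and $Q_i\in\Pic^0(A)$ is torsion. Since $\End(q_i^*\cF_i)=\End(\cF_i)$, the Krull--Schmidt theorem shows that every direct summand of $g_*\omega_X$ has the same form. We only need one property of a non-zero M-regular sheaf $\cF$ on $B$: we have $H^0(B,\cF\otimes Q)\neq 0$ for all $Q\in\Pic^0(B)$. This follows from \cite[Proposition 2.13]{PP} and semicontinuity.

\begin{rema}\label{strategy}
Here is the plan of the proof. A simple motive $N$ occurring in $M$ with maximal level $w$ contributes classes of type $(0,w)$ to $H^*(M)$, and no other piece of $M$ can cancel them. If there are no such classes, (\ref{decomposition}) forces $N$ to be a twisted pull-back from a quotient of $A$, as in Example \ref{example}. We would like to remove $N$ from $M$ and to continue. The motive $j_!N_U$ is of no use for this, because the boundary of $U$ need not be a pull-back. We therefore construct a canonical extension $I(N)$ of $N$ to $A$, which receives a morphism from $M$ and is again a direct summand of a twisted pull-back.
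\end{rema}

\section{Envelopes}

\subsection{Truncation}
Let $\cR(S)$ be the thick subcategory of the $R\in\DM(S)$ such that $\Hom(M,u^*R)=0$ for every smooth morphism $u: S'\rightarrow S$ and every $M\in\cD(S')$. It is stable under smooth pull-backs. By smooth base change and adjunction, it is also stable under $f_*$ for every morphism $f$.

If $P$ is as in Lemma \ref{generic} and has no cohomology in degrees $0$ and $1$, then $P\in\cR(S)$ by Lemmas \ref{field} and \ref{generic}. In particular, $\Q_X(-1)\in\cR(X)$ for $X$ smooth. Taking direct images, we get
\begin{eqnarray}\label{twist}
\cC(S)(-1)\subset\cR(S).
\end{eqnarray}

\begin{prop}\label{truncation}
Every $C\in\cC(S)$ fits in a triangle $\tau C\rightarrow C\rightarrow R$ with $\tau C\in\cD(S)$ and $R\in\cR(S)$. The functor $\tau$ commutes with smooth pull-backs.
\end{prop}
\begin{proof}
Such a triangle is unique, so the second assertion follows from the first. We prove that $\cC(S)\subset\langle\cD(S),\cR(S)\rangle$ by noetherian induction on $S$. We may assume that $S$ is reduced and that $C=g_*\Q_X$, with $X$ smooth and connected and $g$ projective.

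Let $j: U\rightarrow S$ be a smooth irreducible open subset over which $g$ is smooth. After shrinking $U$, the decomposition (\ref{murre}) of the generic fiber extends to $j^*C=N\oplus P$, with $N\in\cD(U)$ and $P\in\cR(U)$. The motive $j_*P$ lies in both $\cC(S)$ and $\cR(S)$. Complete the natural morphism to a triangle $C_1\rightarrow C\rightarrow j_*P$. Then $C_1\in\cC(S)$ and $j^*C_1=N$. If $i$ is the inclusion of $S\setminus U$, we have a triangle
$$j_!N\rightarrow C_1\rightarrow i_*i^*C_1.$$
The first term is in $\cD(S)$ and the last one is in $\langle\cD(S),\cR(S)\rangle$ by induction. Hence $C_1$ and $C$ are in $\langle\cD(S),\cR(S)\rangle$.
\end{proof}

\subsection{Construction of envelopes}
In the rest of this section, $Z\subset A$ is an irreducible closed subvariety of dimension $d$, with generic point $\eta$ and function field $k$.

\begin{defi}
An {\em envelope} along $Z$ is a motive $I\in\cD(A)$, supported on $Z$, such that $\Hom(M,I)=0$ for all $M\in\cD(A)$ with $M_{\eta}=0$.
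\end{defi}

The envelopes along $Z$ form a thick subcategory. If $I$ is one of them and $M\in\cD(A)$, localization gives $\Hom(M,I)=\Hom(M|_U,I|_U)$ for every dense open subset $U\subset Z$. By continuity,
\begin{eqnarray}\label{adjunction}
\Hom(M,I)=\Hom(M_{\eta},I_{\eta}).
\end{eqnarray}
Thus $I$ is determined by $N=I_{\eta}$, and we write $I=I(N)$. Any direct sum decomposition of $N$ lifts to $I(N)$.

\begin{lemm}\label{envelope}
Let $N$ be a motive of type $e$ over $k$.
\begin{itemize}
\item[(1)] The envelope $I(N)$ exists.
\item[(2)] If $y\neq\eta$ and $I(N)_y^{e'}\neq 0$, then $\dim y+e'<d+e$.
\item[(3)] If $q: A'\rightarrow A$ is a surjective homomorphism of abelian varieties with connected kernel, $q^*I(N)$ is an envelope along $q^{-1}(Z)$.
\end{itemize}
\end{lemm}
\begin{proof}
We may assume that $N$ is simple. There is then a smooth connected projective variety $X$ of dimension $d+e$ and a morphism $g: X\rightarrow A$ with image $Z$ such that $N$ is a direct summand of $h^e(X_{\eta})$. Put $I=\tau(g_*\Q_X)$. Since $\tau$ commutes with restriction to open subsets, $I$ is supported on $Z$ and $I_{\eta}=h^0(X_{\eta})\oplus h^1(X_{\eta})$. If $M\in\cD(A)$ and $M_{\eta}=0$, then
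$$\Hom(M,I)=\Hom(M,g_*\Q_X)=\Hom(g^*M,\Q_X)=0$$
by Lemma \ref{generic}. So $I$ is an envelope, and it has a direct summand $I(N)$. This proves (1).

In (2), we have $\dim y\leq d-1$, and the only case to exclude is $e=0$, $e'=1$, $\dim y=d-1$. When $e=0$, the morphism $g$ is finite over a neighborhood of such a point $y$. On this neighborhood, $g_*\Q_X$ has stalks of type $0$ and is equal to its truncation. Hence $I_y^1=0$.

For (3), let $g': X'=X\times_AA'\rightarrow A'$ be the projection. The variety $X'$ is smooth, connected and projective, and $q^*I=\tau(g'_*\Q_{X'})$. We have just seen that such a motive is an envelope.
\end{proof}

\subsection{Envelopes without top forms}

\begin{prop}\label{technical}
Let $N$ be a motive of type $e$ over $k$ and let $w=d+e$. If the Hodge type $(0,w)$ does not occur in $H^*(I(N))$, then $p_*I(N)=0$.
\end{prop}
\begin{proof}
We may assume that $N$ is simple. Take $g: X\rightarrow Z$ as in the proof of Lemma \ref{envelope}. Let $j: U\rightarrow Z$ be a small affine open subset, with $X_U=g^{-1}(U)$, such that $I(N)|_U$ is a spreading $N_U$. Let $V\subset R^eg_*\Q$ be the corresponding variation of Hodge structures on $U$.\\

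{\bf Step 1} {\em The variation $V$ defines a non-zero direct summand $\cS$ of $g_*\omega_X$, and $H^0(A,\cS)=0$.}\\

Write $R^eg_*\Q=V\oplus V^{\perp}$, using the intersection form on the fibers. On $U$, we get
$$g_*\omega_X=(\omega_U\otimes F^eV)\oplus(\omega_U\otimes F^eV^{\perp}),$$
and this decomposition is orthogonal for the Hodge metric. A holomorphic top form extends across a proper analytic subset exactly when it is locally square integrable. Hence the two components of a local section of $g_*\omega_X$ are again local sections of $g_*\omega_X$. We obtain $g_*\omega_X=\cS\oplus\cS^{\perp}$ on $A$, and this decomposition is algebraic by GAGA. As $V$ is non-zero and effective of weight $e\leq 1$, we have $F^eV\neq 0$ and $\cS\neq 0$.

Assume that $\cS$ has a non-zero section $s\in H^0(X,\omega_X)$. Its class in $H^w(X_U,\C)$ is non-zero. Since $U$ is affine, the Leray spectral sequence identifies $H^d(U,R^eg_*\Q)$ with a mixed Hodge substructure of $H^w(X_U,\Q)$. The class of $s$ is the de Rham class of a $d$-form on $U$ with values in $V$, so it lies in $H^d(U,V)_{\C}$. Thus the type $(w,0)$ occurs in $H^d(U,V)$. By Poincar\'e duality, $(0,w)$ occurs in $H^d_c(U,V)=H^w(j_!N_U)$.

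The cone of $j_!N_U\rightarrow I(N)$ has level $<w$ by Lemma \ref{envelope} (2). By Lemma \ref{level}, the type $(0,w)$ then occurs in $H^*(I(N))$, contrary to the assumption.\\

By (\ref{decomposition}), $\cS$ has a non-zero direct summand $q^*\cF\otimes Q$. Here $q: A\rightarrow B$ is a quotient with connected kernel $K$, the sheaf $\cF$ is M-regular, and $Q$ is torsion. Since $H^0(A,\cS)=0$, the line bundle $Q$ does not come from $B$. In other words,
\begin{eqnarray}\label{nontrivial}
Q|_K\not\simeq\cO_K.
\end{eqnarray}
Moreover, $g_*\omega_X$ is torsion-free on $Z$, so $Z=q^{-1}(Z_B)$ with $Z_B=\Supp\cF$. Let $\C_Q$ be the rank one local system of finite order associated with $Q$. For $b\in Z_B$, put $K_b=q^{-1}(b)$ and $U_b=U\cap K_b$.\\

{\bf Step 2} {\em For $b\in Z_B$ general, $V_{\C}\otimes\C_Q$ has a non-zero flat section over $U_b$.}\\

Let $g_b: X_b\rightarrow K_b$ be the restriction of $g$. The variety $X_b$ is smooth of dimension $\dim K+e$, and $(g_*\omega_X)|_{K_b}\simeq g_{b*}\omega_{X_b}$ by generic base change. The projection onto $q^*\cF\otimes Q$ therefore gives a morphism
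$$\varphi: g_{b*}\omega_{X_b}\rightarrow Q|_{K_b}$$
which is surjective on $\cS|_{K_b}$. By Koll\'ar's theorem \cite[Theorem 3.1]{Ko}, $g_{b*}\omega_{X_b}$ is a direct summand of $\mathbf{R}g_{b*}\omega_{X_b}$. Since $\omega_{K_b}$ is trivial, Grothendieck duality gives
$$\Hom(\mathbf{R}g_{b*}\omega_{X_b},Q|_{K_b})=H^e(X_b,g_b^*Q).$$
Hence there is a class $\xi\in H^e(X_b,g_b^*Q)$ such that, over $U_b$, the morphism $\varphi$ is the cup product with $\xi$ followed by integration along the fibers.

By Hodge theory, $\xi$ lifts to $H^e(X_b,g_b^*\C_Q)$. The restrictions of this lift to the fibers form a flat section of $R^eg_*\C\otimes\C_Q$ over $U_b$. It pairs non-trivially with $F^eV$, because $\varphi$ is surjective on $\cS|_{K_b}$. Its component in $V_{\C}\otimes\C_Q$ is thus non-zero.\\

Let $\pi:\tilde{A}\rightarrow A$ be the cyclic isogeny defined by $Q$, with kernel $G$. Let $L$ be the direct summand of $\pi_*\Q_{\tilde{A}}$ cut out by the idempotent of $\Q[G]$ which corresponds to the faithful characters. It is dualizable and self-dual, its stalks are of type $0$, and its complex realization has $\C_Q$ as a direct summand.\\

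{\bf Step 3} {\em We have $q_*L=0$ in $\DM(B)$.}\\

Let $\tilde{K}$ be the neutral component of $\pi^{-1}(K)$ and let $G_K=G\cap\tilde{K}$. As $\pi^*Q$ is trivial, (\ref{nontrivial}) shows that $G_K\neq 0$. Let $\pi':\tilde{A}/G_K\rightarrow A$ be the induced isogeny. No faithful character is trivial on $G_K$, so $L$ is a direct summand of the cone of $\pi'_*\Q\rightarrow\pi_*\Q$.

Over a geometric point of $B$, the morphism $\tilde{A}\rightarrow\tilde{A}/G_K$ is a disjoint union of copies of $\tilde{K}\rightarrow\tilde{K}/G_K$. An isogeny is an isomorphism of rational motives \cite{DeM}. By proper base change, all stalks of $q_*L$ vanish.\\

{\bf Step 4} {\em There is a motive $N_B$ of type $e$ over $k_B=\C(Z_B)$ such that $N$ is a direct summand of $L_{\eta}\otimes (N_B)_k$.}\\

The extension $k/k_B$ is regular, and $N\otimes L_{\eta}$ is of type $e$. By Step 2, its local system has non-zero invariants on $U_b$. We take $b$ very general. Then an isomorphism of fields $\C\simeq\overline{k_B}$ identifies all our data over $b$ with those over the geometric generic point of $Z_B$ (see \cite[Lemma 2.1]{Vi}).

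If $e=0$, the Galois representation $N\otimes L_{\eta}$ has non-zero invariants under the Galois group of $\overline{k}$ over $k\overline{k_B}$. These invariants form a representation $N_B$ of the absolute Galois group of $k_B$.

If $e=1$, let $J$ be an abelian variety over $k$ corresponding to $N\otimes L_{\eta}$. By the theorem of the fixed part and the description of abelian schemes by their variations of Hodge structures \cite[4.1.2 and 4.4.3]{De}, a non-zero abelian variety defined over $\overline{k_B}$ is an isogeny factor of $J$ over $k\overline{k_B}$. The Chow trace commutes with extension of the constant field (see \cite{Co}), so the $k/k_B$-trace of $J$ is non-zero. Let $N_B$ be the corresponding motive of type $1$.

In both cases there is a non-zero morphism $(N_B)_k\rightarrow N\otimes L_{\eta}$, and hence a non-zero morphism $L_{\eta}\otimes (N_B)_k\rightarrow N$. It is split surjective, as $N$ is simple and the category of motives of type $e$ is semisimple.\\

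We can now conclude. By Lemma \ref{envelope} (3), $q^*I(N_B)$ is an envelope along $Z$. So is $L\otimes q^*I(N_B)$, since tensoring with $L$ preserves $\cD(A)$ and is adjoint to itself. By Step 4, $I(N)$ is a direct summand of this envelope. By Step 3 and the projection formula,
$$q_*\big(L\otimes q^*I(N_B)\big)=q_*L\otimes I(N_B)=0.$$
Therefore $q_*I(N)=0$, and $p_*I(N)=0$.
\end{proof}

\section{General case}

\subsection{Induction on the level}

\begin{prop}\label{induction}
Let $M\in\cD(A)$. If $\gr^0_FH^*(M)=0$, then $p_*M=0$.
\end{prop}
\begin{proof}
We argue by induction on $w=\lambda(M)$, the case $M=0$ being clear. Let $\Sigma$ be the finite set of pairs $(x,e)$ with $\dim x+e=w$ and $M_x^e\neq 0$.

For $(x,e)\in\Sigma$, there is a canonical morphism $M_x\rightarrow M_x^e$. This holds by definition if $e=1$. If $e=0$, then $M_x^1=0$ by the maximality of $w$, so $M_x=M_x^0$. The object $M_x^e$ is a direct sum of shifts of motives of type $e$, so it has an envelope along the closure of $x$. By (\ref{adjunction}), we get a triangle in $\cD(A)$
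$$M_1\rightarrow M\rightarrow I,\qquad I=\bigoplus_{(x,e)\in\Sigma}I(M_x^e).$$

Consider a pair $(y,e')$ with $\dim y+e'\geq w$. By Lemma \ref{envelope} (2), the summand $I(M_x^e)$ contributes to $I_y^{e'}$ only if $(y,e')=(x,e)$. Hence $M_y^{e'}\rightarrow I_y^{e'}$ is an isomorphism if $(y,e')\in\Sigma$, and both sides vanish otherwise. It follows that $\lambda(M_1)<w$.

The type $(0,w)$ does not occur in $H^*(M_1)$ by Lemma \ref{level}, and it does not occur in $H^*(M)$ by assumption. So it does not occur in $H^*(I)$. Proposition \ref{technical}, applied to each direct summand, gives $p_*I=0$. Thus $p_*M_1\simeq p_*M$. In particular $\gr^0_FH^*(M_1)=0$, and $p_*M_1=0$ by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $g: X\rightarrow A$ and $a: Y\rightarrow A$ be the structure morphisms, and let $M$ be the cone of $a_*\Q_Y\rightarrow g_*\Q_X$. Then $M\in\cD(A)$ and $p_*M$ is the cone of $f^*: h(Y)\rightarrow h(X)$. Case (1) is Proposition \ref{induction}.

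In case (2), let $Z=a(Y)$ and $n=\dim Z$. By adjunction and Lemma \ref{generic}, $a_*\Q_Y$ and $g_*\Q_X$ are envelopes along $Z$. Hence $M=I(M_{\eta})$, where $M_{\eta}$ is of type $0$. As $f^*$ is injective on cohomology, $H^*(M)$ is its cokernel. Since $p_g(X)=p_g(Y)$, the type $(0,n)$ does not occur in it. We conclude by Proposition \ref{technical}.
\end{proof}

\subsection{Motives of curve type}

\begin{defi}
A motive $M\in\DM(S)$ is {\em of curve type} if, for every $x\in S$, the stalk $M_x$ lies in the thick subcategory generated by the $h(C)(r)$, where $C$ is a smooth projective curve over $k(x)$ and $r\in\mathbb{Z}$.
\end{defi}

\begin{theo}\label{general}
Let $M$ be a motive of curve type on a complex abelian variety $A$. If $H^*(M)=0$, then $p_*M=0$ in $\DM(\C)$.
\end{theo}
\begin{proof}
For $m\geq -1$, let $\cD_m$ be the thick subcategory of $\DM(A)$ generated by the $\cD(A)(-r)$ with $0\leq r\leq m$. Thus $\cD_{-1}=0$. By Lemma \ref{level}, $\cD_m\subset\cC(A)$. By (\ref{twist}), $\Hom(\cD(A),\cD_{m-1}(-1))=0$, and hence
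$$\cD_m=\langle\cD(A),\cD_{m-1}(-1)\rangle\qquad\text{for } m\geq 0.$$

For a curve $C$, we have $h(C)=h^0(C)\oplus h^1(C)\oplus h^0(C)(-1)[-2]$. By continuity, localization and noetherian induction, $M$ therefore lies in the thick subcategory generated by finitely many Tate twists of $\cD(A)$. After twisting $M$, we may assume that $M\in\cD_m$, and we argue by induction on $m$.

Take a triangle
$$M_0\rightarrow M\rightarrow M_1(-1),\qquad M_0\in\cD(A),\quad M_1\in\cD_{m-1}.$$
The Hodge types $(r,s)$ of $H^*(M_1(-1))$ satisfy $r\geq 1$. Since $H^*(M)=0$, we get $\gr^0_FH^*(M_0)=0$. By Proposition \ref{induction}, $p_*M_0=0$. Hence $p_*M\simeq p_*M_1(-1)$. Then $H^*(M_1)=0$, and $p_*M_1=0$ by induction.
\end{proof}

\begin{lemm}\label{closed}
Let $g: X\rightarrow A$ be a projective morphism whose closed fibers are of curve type. Then $g_*\Q_X$ is of curve type.
\end{lemm}
\begin{proof}
The stalk at $x\in A$ is $h(X_x)$. For a very general closed point $z$ in the closure of $x$, an isomorphism of fields $\C\simeq\overline{k(x)}$ identifies $X_z$ with the geometric fiber over $x$, as in Step 4 above. So $h(X_x)$ is of curve type over $\overline{k(x)}$, and by continuity over a finite extension $k'$ of $k(x)$. The direct image from $k'$ to $k(x)$ preserves the motives of curve type, and $h(X_x)$ is a direct summand of the direct image of $h(X_x)_{k'}$.
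\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g: X\rightarrow A$ and $a: Y\rightarrow A$ be the structure morphisms. By Lemma \ref{closed}, the cone $M$ of $a_*\Q_Y\rightarrow g_*\Q_X$ is of curve type, and $H^*(M)=0$ by assumption. By Theorem \ref{general}, the cone $p_*M$ of $f^*: h(Y)\rightarrow h(X)$ is zero. The statement on higher Chow groups follows by applying $\Hom(-(r)[2r+i],\Q)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tori}]
Let $f: X\rightarrow A$ be an isomorphism on rational cohomology. An ample class on $X$ is then a pull-back from $A$, so $f$ contracts no curve and is finite. We apply Theorem \ref{main} with $Y=A$. If $X$ is a smooth rational cohomology torus, $a_X^*$ is bijective on $H^1$, and hence on the whole cohomology ring. The last assertion follows, since Chow motives form a full subcategory of $\DM(\C)$ by (\ref{hom}).
\end{proof}

Theorem \ref{general} applies equally to direct summands cut out by correspondences over $A$. We give one instance.

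\begin{coro}\label{automorphism}
Let $X$ be a smooth projective variety whose Albanese morphism has all its closed fibers of curve type. An automorphism $\sigma$ of $X$ of finite order which acts trivially on $H^*(X,\Q)$ acts trivially on the Chow motive of $X$, and hence on $\CH^*(X)_{\Q}$.
\end{coro}
\begin{proof}
As $\sigma$ is trivial on $H^1(X,\Q)$, it acts on $A_X$ by a translation of finite order. Let $A$ be the quotient of $A_X$ by this translation. The morphism $g: X\rightarrow A$ is $\sigma$-invariant, and its closed fibers are disjoint unions of fibers of $a_X$. Let $\epsilon\in\End(g_*\Q_X)$ be the average of the powers of $\sigma^*$, and let $M$ be the image of the idempotent $1-\epsilon$. Then $M$ is of curve type by Lemma \ref{closed}, and $H^*(M)=0$. By Theorem \ref{general}, $p_*M=0$. Hence $\epsilon$ is the identity on $h(X)$, and so is $\sigma^*=\sigma^*\epsilon=\epsilon$.
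\end{proof}

\end{document}
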